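\documentclass[11pt,fleqn]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\tO}{\tilde O}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\title{A Nonlinear Dvoretzky Theorem for $\ell_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every $n$-point metric space has a subset of size $n^{1-\eps}$ that embeds into Hilbert space with distortion $O(1/\eps)$, and for general metrics this is optimal. For the Hamming cube, distortion roughly $\eps^{-1/2}$ suffices, but for arbitrary subsets of $\ell_1$ the best known bound has been the general one. We improve it by a power of $\eps$:
\begin{quote}
\emph{Every $n$-point subset of $\ell_1$ contains $n^{1-\eps}$ points that embed into $\ell_2$ with distortion $\eps^{-5/6}$, up to a factor polylogarithmic in $1/\eps$.}
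\end{quote}
The proof is based on an entropy-regularized projection, for which we establish nonlinear counterparts of the low $M^*$ estimate and of the little Grothendieck theorem.
\end{abstract}

\section{Introduction}

The metric Ramsey problem asks for large, nearly Euclidean subsets of a finite metric space. It was introduced by Bourgain, Figiel and Milman \cite{BFM86} as a nonlinear form of Dvoretzky's theorem. Write $c_2(X)$ for the least distortion of an embedding of $X$ into Hilbert space. Sharpening a theorem of Bartal, Linial, Mendel and Naor \cite{BLMN05}, Mendel and Naor obtained the following bound.

\begin{theorem}[Mendel and Naor \cite{MN07}]\label{thm:MN}
For every $0<\eps<1$, every $n$-point metric space has a subset $X'$ with $|X'|\ge n^{1-\eps}$ and $c_2(X')=O(1/\eps)$.
\end{theorem}

Expanders show that the order $1/\eps$ is optimal \cite{BLMN05}. Expanders, however, are far from being subsets of $\ell_1$, and for the Hamming cube the right order is $\eps^{-1/2}$, up to a logarithmic factor \cite{BLMN05}. When no points may be discarded, all subsets of $\ell_1$ are known to do as well as the cube: Bourgain's bound $O(\log n)$ improves to $O(\sqrt{\log n})$, by a theorem of Chang, Naor and Ren \cite{CNR24}. That theorem gives no information when $\eps$ is fixed and $n$ grows, which leaves the following basic question.

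\begin{question}\label{q}
Does every $n$-point subset of $\ell_1$ have a subset of size $n^{1-\eps}$ whose Euclidean distortion is $o(1/\eps)$, uniformly in $n$?
\end{question}

The proofs of Theorem \ref{thm:MN} produce subsets that are close to ultrametrics. This route cannot answer Question \ref{q}, because ultrametrics require distortion $\Omega(1/\eps)$ already for subsets of $\{1,\ldots,n\}$.

\subsection{Results and Techniques}

\paragraph{Large Euclidean subsets.}
We answer Question \ref{q} affirmatively, with a polynomial gain.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for every $0<\eps<1/2$, every $n$-point set $X\subset\ell_1$ has a subset $X'$ with
\[
|X'|\ge n^{1-\eps}\qquad\text{and}\qquad c_2(X')\le C\,\eps^{-5/6}\log^C(2/\eps).
\]
\end{theorem}

The theorem does not determine the optimal exponent, and we do not claim that it is $5/6$. The cube shows that it is at least $1/2$.

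\paragraph{Embedding for a single band.}
Let $L\approx\eps^{-1/3}$. We group the dyadic distance scales into \emph{bands} of $L$ consecutive scales. Most of the work goes into Theorem \ref{thm:band}, which constructs, on a large subset, a map that separates all pairs whose distance lies in a given band. The map is $\tO(L^{5/2})$-Lipschitz, and it is \emph{constant} on pairs that are closer than the bottom of the band by a factor $L^2$. Because of the last property, the Lipschitz constants of different bands do not accumulate.

\paragraph{Technical contribution.}
Suppose the ball sizes grow by a factor $e^B$ across the band. We may then afford to keep each point with probability only about $e^{-\eps B}$. Each scale is handled by an entropy-regularized projection onto the convex hull of a net. These maps may stretch some pairs by as much as $\sqrt B$, but we show that the stretched directions at any one point have small metric entropy (Lemma \ref{lem:complexity}). Hence they can be removed cheaply, in the way that a random section removes the spikes of a convex body.

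Making the map locally constant is more delicate. We can afford clusters that are separated only by a $1/L^2$ fraction of their diameter. Moving each point to the center of its cluster would thus multiply the Lipschitz constant by $L^2$. Instead, we represent each cluster by a noisy vector and threshold its coordinates. The result depends on the Gaussian noise in a Lipschitz way as a map into $L_1$. For such inputs our projections have small variance (Lemma \ref{lem:proj}(iii)), and the factor $L^2$ ends up multiplying only $\tO(\sqrt L)$.

\subsection{Related work}

Table \ref{tab} compares Theorem \ref{thm:main} with earlier bounds.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|l|}
\hline
Reference & Space & Subset size & Euclidean distortion\\
\hline\hline
\cite{BLMN05} & any metric & $n^{1-\eps}$ & $O(\eps^{-1}\log(2/\eps))$\\
\cite{MN07} & any metric & $n^{1-\eps}$ & $O(\eps^{-1})$\\
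\cite{BLMN05} & Hamming cube & $n^{1-\eps}$ & $\eps^{-1/2}$, up to logarithms\\
\cite{CNR24} & subset of $\ell_1$ & $n$ & $O(\sqrt{\log n})$\\
Theorem \ref{thm:main} & subset of $\ell_1$ & $n^{1-\eps}$ & $O(\eps^{-5/6}\log^C(2/\eps))$\\
\hline
\end{tabular}
\caption{Euclidean subsets of $n$-point metric spaces.}\label{tab}
\end{table}

Several of our ingredients are borrowed. Charging each scale to the local growth of balls comes from measured descent \cite{KLMN05} and Ramsey partitions \cite{MN07}. The reduction to bounded aspect ratio uses the random ordering of \cite{CKR05,MN07} and the weighted Ramsey method of \cite{BLMN05}. We glue local maps by applying Schoenberg's bounded transform and multiplying by Lipschitz cutoffs, as do Bartal, Recht and Schulman \cite{BRS11} and Gottlieb and Krauthgamer \cite{GK15}. The coupling in Lemma \ref{lem:hub} is a form of correlated sampling \cite{KT02}, and the sampling in Lemma \ref{lem:complexity} is in the spirit of Maurey's empirical method. Lemmas \ref{lem:proj}(iii) and \ref{lem:section} are modeled on the little Grothendieck theorem and on the low $M^*$ estimate \cite{PT86}, respectively.

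\section{Preliminaries and tools}\label{sec:prelim}

Throughout, $L\ge 64$ is a power of $2$. The notation $O(\cdot)$ hides absolute constants, and $\tO(\cdot)$ hides a factor $(\log L)^{O(1)}$ and nothing else. Logarithms are natural unless indicated otherwise.

\paragraph{Cut representation.}
A finite subset of $\ell_1$ is a nonnegative combination of cut metrics. We may therefore assume that $X\subset\{0,1\}^\Omega$, where $\Omega$ is a finite set with a measure $\nu$ of full support. We write $\|\cdot\|$ and $\ip\cdot\cdot$ for the norm and inner product of $H=L_2(\nu)$, and $\|\cdot\|_1$ for the norm of $L_1(\nu)$. Thus
\[
d(x,y)=\|x-y\|_1=\|x-y\|^2,\qquad \forall x,y\in X.
\]
For small sets we use the bound $c_2(X)=O(\sqrt{\log|X|})$, valid for every finite $X\subset\ell_1$ with at least two points \cite{CNR24}.

\paragraph{Nets and local growth.}
Let $B(x,r)$ be the closed ball in $X$. A set is \emph{$r$-separated} if its nonzero distances exceed $r$, and an \emph{$r$-net} is a maximal $r$-separated subset. A nonempty $N\subset X$ is \emph{$(r,\beta)$-sparse} if $\sum_{c\in N}e^{-\beta d(c_0,c)/(8r)}\le e^\beta$ for every $c_0\in N$. For $i\in\mathbb Z$ define
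\[
\gamma_i(x)=\sum_{j\ge0}2^{-j}\log\frac{|B(x,2^{i+j+2})|}{|B(x,2^{i-1})|}.
\]

\begin{lemma}\label{lem:growth}
Let $x,x'\in X$, and let $N\subset X$ be nonempty and $2^i$-separated.
\begin{enumerate}
\item[(i)] $\sum_{l\in\mathbb Z}\gamma_l(x)=8\log|X|$.
\item[(ii)] If $d(x,x')\le2^{i-2}$, then $\gamma_i(x')\le4\gamma_{i-1}(x)$.
\item[(iii)] For $k\ge i$, we have $\log|N\cap B(x,2^k)|\le\max_{c\in N}\min\{2^{k-i}\gamma_i(c),\ \sum_{l=i}^k\gamma_l(c)\}$.
\item[(iv)] If $\gamma\ge1$ and $\gamma_i\le\gamma$ on $N$, then $N$ is $(2^i,32\gamma)$-sparse.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{app}.

\paragraph{The Gaussian transform.}
By Schoenberg \cite{Sch38}, for each $r>0$ there is a map $T_r$ from $H$ to a Hilbert space with $\ip{T_rv}{T_rv'}=r^2e^{-\|v-v'\|^2/(2r^2)}$. It is $1$-Lipschitz, and $\|T_rv\|=r$.

\paragraph{Information inequalities.}
For distributions $p,p'$ let $J(p,p')=\KL(p\|p')+\KL(p'\|p)$. Pinsker's inequality bounds their total variation distance by $\frac12\sqrt{J(p,p')}$. The Gibbs variational inequality states that
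\begin{equation}\label{eq:gibbs}
\E_pF\le\KL(p\|p')+\log\E_{p'}e^F .
\end{equation}
Fano's inequality implies that if $M$ distributions have pairwise divergences at most $\kappa$, and a test identifies each of them with probability at least $\frac12$, then $\log M\le2\kappa+2\log2$.

\paragraph{Gaussian processes and tails.}
The letters $G,G',G_0$ denote independent standard Gaussian vectors. A centered $\eta$-Lipschitz function $F(G)$ satisfies $\E e^{\theta F}\le e^{\theta^2\eta^2/2}$.

Let $\psi$ map a finite set $Y$ into a Euclidean space. We say that $\psi$ has \emph{complexity} at most $A$ if, for every $R>0$, the set $Y$ can be partitioned into at most $e^{A^2/R^2}$ parts whose images have diameter at most $R$. If in addition $|Y|\le e^M$ and $x\in Y$, then Dudley's inequality gives
\begin{equation}\label{eq:dudley}
\E\max_{y:\ \|\psi(y)-\psi(x)\|\le R}\ip G{\psi(y)-\psi(x)}
\le O(1)\int_0^{2R}\min\{\sqrt M,A/t\}\,dt
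\le C_0A\log\Big(2+\frac{R\sqrt M}{A}\Big).
\end{equation}
We also need a tail bound that is proportional to the variance. It is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:tail}
Let $Z=\sum_kZ_k$, where the $Z_k$ are independent and centered, $Z_k$ ranges over an interval of length $l_k$, and $\sum_kl_k^2\le\zeta^2$. Then for $\theta\ge1$,
\[
\E\big[|Z|\,1_{\{|Z|>\theta\zeta\}}\big]=O(e^{-\theta^2/2})\cdot\E Z^2/\zeta .
\]
\end{lemma}

\section{Entropic Projections and Random Restrictions}

\subsection{Entropic projections}

Let $N$ be $(r,\beta)$-sparse and put $\lambda=\beta/r$. For $\xi\in H$, let $p_\xi$ be the distribution on $N$ that minimizes the strictly convex function
\begin{equation}\label{eq:obj}
\sum_{c\in N}p(c)\log p(c)+\lambda\,\E_{c\sim p}\|\xi-c\|^2+\lambda\|\xi-\E_{c\sim p}\,c\|^2 .
\end{equation}
The \emph{entropic projection} onto $N$, with parameters $(r,\beta)$, is $u(\xi)=\E_{c\sim p_\xi}c\in[0,1]^\Omega$.

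\begin{lemma}\label{lem:proj}
The entropic projection has the following properties.
\begin{enumerate}
\item[(i)] For all $\xi,\xi'\in H$,
\begin{equation}\label{eq:key}
\tfrac1{2\lambda}J(p_\xi,p_{\xi'})+\|u(\xi)-u(\xi')\|^2=2\ip{\xi-\xi'}{u(\xi)-u(\xi')}.
\end{equation}
In particular, $u:H\to H$ is $2$-Lipschitz.
\item[(ii)] For $\xi\in H$, $c_0\in N$ and $0\le\sigma\le1/(8\sqrt\lambda)$,
\[
\E_G\,\E_{c\sim p_{\xi+\sigma G}}\|c-c_0\|^2\le12\|\xi-c_0\|^2+4r .
\]
By convexity, the same bound holds for $\E_G\|u(\xi+\sigma G)-c_0\|^2$.
\item[(iii)] If $\xi(\cdot)$ is $\eta$-Lipschitz from $H$ to $L_1(\nu)$, then $\E\|u(\xi(G))-u(\xi(G'))\|^2\le8\lambda\eta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The minimizer of \eqref{eq:obj} has full support, and the first-order condition reads
\[
\log p_\xi(c)=-\lambda\|c\|^2+2\lambda\ip{2\xi-u(\xi)}c+\mathrm{const}(\xi).
\]
Substituting this into $J=\sum_c(p_\xi(c)-p_{\xi'}(c))(\log p_\xi(c)-\log p_{\xi'}(c))$ gives (i).

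For (ii), compare $p=p_{\xi+\sigma G}$ with the point mass at $c_0$ in \eqref{eq:obj}. Expanding the squares and dropping a nonnegative term,
\[
\sum_cp(c)\log p(c)+\lambda\E_p\|\xi-c\|^2-4\lambda\sigma\E_p\ip G{c-c_0}\le2\lambda\|\xi-c_0\|^2 .
\]
Now use $\|\xi-c\|^2\ge\frac12\|c-c_0\|^2-\|\xi-c_0\|^2$, and then \eqref{eq:gibbs} with $p'$ uniform, to get
\[
\tfrac\lambda4\E_p\|c-c_0\|^2\le3\lambda\|\xi-c_0\|^2+\log\sum_{c\in N}\exp\Big(-\tfrac\lambda4\|c-c_0\|^2+4\lambda\sigma\ip G{c-c_0}\Big).
\]
Since $8\lambda^2\sigma^2\le\lambda/8$, Jensen's inequality and sparsity bound the expectation of the last term by $\beta=\lambda r$. This proves (ii).

For (iii), let $p=p_{\xi(G)}$, $p'=p_{\xi(G')}$ and $F_c(G)=\ip{\xi(G)-\E\xi}c$. As $c$ is $\{0,1\}$-valued, $F_c$ is $\eta$-Lipschitz, and it is centered. Apply \eqref{eq:gibbs} to $c\mapsto4\lambda F_c(G)$ and take expectations. Since $p'$ is independent of $G$,
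\[
4\lambda\,\E\,\E_{c\sim p}F_c(G)\le\tfrac12\E J(p,p')+8\lambda^2\eta^2 .
\]
The right side of \eqref{eq:key}, for the pair $\xi(G),\xi(G')$, has expectation $4\,\E\,\E_{c\sim p}F_c(G)$. The terms involving $J$ cancel, and (iii) follows.
\end{proof}

The next lemma concerns many projections at once. Its bound does not depend on the number of input points.

\begin{lemma}\label{lem:complexity}
Let $u_\alpha$, $\alpha\in S$, be entropic projections with parameters $(r_\alpha,\beta_\alpha)$, where $\sum_\alpha\beta_\alpha\le B$. Assume each $r_\alpha$ is a power of $2$, and no value occurs more than $K$ times. Let $\xi_y\in[0,1]^\Omega$ for $y$ in a finite set $Y$, and let $p_{\alpha,y}$ be the distribution that defines $u_\alpha(\xi_y)$. Suppose that $U\subset\Omega$, $\delta>0$ and $\ell\ge1$ satisfy, for all $y,y',\alpha$,
\[
\|\xi_y-\xi_{y'}\|^2\le\delta,\qquad
\int_{\Omega\setminus U}|\xi_y-\xi_{y'}|\,d\nu\le\delta,\qquad
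\E_{c\sim p_{\alpha,y}}\|c-u_\alpha(\xi_y)\|^2\le e^\ell\delta .
\]
Then $f(y)=\bigoplus_\alpha\sqrt{r_\alpha}\,u_\alpha(\xi_y)$ has complexity $O\big(K\sqrt B\,(\sqrt{\delta\nu(U)}+\delta\sqrt\ell)\big)$.
\end{lemma}

\begin{proof}
Let $Q$ be a large constant multiple of $\sqrt{\delta\nu(U)}+\delta\sqrt\ell$. Then $\|\xi_y-\xi_{y'}\|_1\le Q$. Define a seminorm on $H$ and a pseudometric on $Y$ by
\[
\|v\|_*=\max_{y,y'\in Y}\ip{\xi_y-\xi_{y'}}v,\qquad
W_y=\sum_\alpha r_\alpha u_\alpha(\xi_y),\qquad
d_*(y,y')=\|W_y-W_{y'}\|_* .
\]
Write $J_\alpha=J(p_{\alpha,y},p_{\alpha,y'})$. Multiplying \eqref{eq:key} by $r_\alpha$ and summing gives
\begin{equation}\label{eq:sum}
\frac12\sum_\alpha\frac{r_\alpha^2}{\beta_\alpha}J_\alpha+\|f(y)-f(y')\|^2\le2d_*(y,y').
\end{equation}
By Pinsker's inequality, $\|u_\alpha(\xi_y)-u_\alpha(\xi_{y'})\|_\infty\le\frac12\sqrt{J_\alpha}$. Hence, by Cauchy--Schwarz and \eqref{eq:sum}, $d_*\le\frac Q2\sum_\alpha r_\alpha\sqrt{J_\alpha}\le Q\sqrt{Bd_*}$. So $Y$ has $d_*$-diameter at most $Q^2B$.

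We claim that every subset of $d_*$-diameter at most $t$, where $t\le Q^2B$, splits into $\exp(O(K^2Q^2B/t))$ parts of diameter at most $t/2$. This implies the lemma. Indeed, start with $t=Q^2B$ and keep halving as long as $t>R^2/2$. The exponents form a geometric series with sum $O(K^2Q^2B/R^2)$, and by \eqref{eq:sum} the final parts have images of diameter at most $R$.

To prove the claim, we estimate $W_y$ by sampling. Put $k=(64KQ/t)^2B$ and $k_\alpha=\lfloor kr_\alpha^2/\beta_\alpha\rfloor$. For every $\alpha$ with $k_\alpha\ge1$, let $\bar c_\alpha$ be the mean of $k_\alpha$ independent samples from $p_{\alpha,y}$. Summing over these $\alpha$, let
\[
\widehat W=\sum r_\alpha\bar c_\alpha,\qquad Z=\widehat W-\E\widehat W,\qquad\text{and note that}\quad\sum r_\alpha^2/k_\alpha\le\zeta^2:=2B/k .
\]
Each omitted index has $r_\alpha<\sqrt{B/k}$. These $r_\alpha$ therefore sum to at most $2K\sqrt{B/k}$, and $\|W_y-\E\widehat W\|_*\le2KQ\sqrt{B/k}=t/32$. For the random part, with $\theta=\sqrt{2\ell}$,
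\[
\|Z\|_*\le\sqrt\delta\,\|Z1_U\|+\delta\theta\zeta+\int|Z|\,1_{\{|Z|>\theta\zeta\}}\,d\nu .
\]
We have $\E Z(\omega)^2\le\zeta^2$ for every $\omega\in\Omega$, and $\E\|Z\|^2\le\zeta^2e^\ell\delta$. By Lemma \ref{lem:tail}, applied to each $Z(\omega)$, the integral has expectation $O(\zeta\delta)$. Thus $\E\|Z\|_*\le Q\zeta\le t/32$. By Markov's inequality, $\|\widehat W-W_y\|_*<t/8$ with probability at least $\frac12$.

Take a $(t/4)$-net of the subset, with respect to $d_*$. The samples identify each net point $y$ with probability at least $\frac12$. By \eqref{eq:sum}, the sample distributions of two net points have divergence at most $\sum_\alpha k_\alpha J_\alpha\le4kt$. By Fano's inequality the net has at most $4e^{8kt}=\exp(O(K^2Q^2B/t))$ points, and the claim follows.
\end{proof}

\subsection{Random restrictions}

In the next two lemmas, $\psi$ maps the vertices of a finite graph $Y$ into a Euclidean space. Every vertex counts as its own neighbor.

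\begin{lemma}\label{lem:hub}
Let $\sigma>0$ and $\kappa\ge1$. Suppose that for every $x\in Y$,
\[
\max_{y\sim x}\|\psi(y)-\psi(x)\|^2\le\kappa\sigma^2,\qquad
\E\max_{y\sim x}\ip G{\psi(y)-\psi(x)}\le\kappa\sigma,
\]
and that $A_x$ is a Borel set with $\Pr[\psi(x)+\sigma G\in A_x]\ge\frac34$. Then there is a random set $Y'\subset Y$, containing each vertex with probability at least $e^{-7\kappa}$, and there are \emph{hubs} $b(x)\in A_x$ for $x\in Y'$, such that adjacent vertices of $Y'$ have the same hub.
\end{lemma}

\begin{proof}
Let $q_x$ be the density of $\psi(x)+\sigma G$. At $b=\psi(x)+\sigma G$,
\[
\log\frac{q_x(b)}{q_y(b)}=\frac{\ip G{\psi(x)-\psi(y)}}\sigma+\frac{\|\psi(x)-\psi(y)\|^2}{2\sigma^2}.
\]
By Markov's inequality, with probability at least $\frac34$ this is at most $5\kappa$ for all $y\sim x$.

Draw one Poisson process of pairs $(b,t)$, $t\ge0$, with Lebesgue intensity. The region $R_x=\{(b,t):t\le q_x(b)\}$ has volume $1$. Keep $x$ if $R_x$ contains exactly one point $(b,t)$ of the process, and this point satisfies
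\[
b\in A_x,\qquad t\le e^{-5\kappa}q_x(b)\le\min_{y\sim x}q_y(b).
\]
In that case set $b(x)=b$. This happens with probability at least $e^{-1}\cdot\frac12\cdot e^{-5\kappa}$. If adjacent $x,y$ are both kept, then the point of $R_x$ also lies in $R_y$, so $b(x)=b(y)$.
\end{proof}

\begin{lemma}\label{lem:section}
Suppose every neighborhood in $Y$ has at most $e^M$ vertices, and $\psi$ has complexity at most $A$ on each neighborhood. For every $R_0>0$ there is a random set $Y'\subset Y$, containing each vertex with probability at least
\[
\exp\Big(-O\big((A/R_0)^2\log^2(2+R_0\sqrt M/A)\big)\Big),
\]
such that $\|\psi(x)-\psi(y)\|\le R_0$ for all adjacent $x,y\in Y'$.
\end{lemma}

\begin{proof}
Call $\|\psi(x)-\psi(y)\|$ the length of the edge $xy$. Consider $R=2^jR_0$, $j\ge1$, such that some edge has length in $(R/2,R]$. Let $W$ be the right side of \eqref{eq:dudley}. That one edge already gives $W\ge R/6$.

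Apply Lemma \ref{lem:hub} to the graph of edges of length at most $R$, with $\kappa=(64W/R)^2$, $\sigma=R^2/(64W)$ and
\[
A_x=\{b:\ \ip{b-\psi(x)}{\psi(y)-\psi(x)}\le4\sigma W\text{ for all neighbors $y$ of $x$ in this graph}\}.
\]
The hypotheses hold by \eqref{eq:dudley} and Markov's inequality. If an edge $xy$ of this graph survives, with hub $b$, then
\[
\|\psi(x)-\psi(y)\|^2=\ip{b-\psi(x)}{\psi(y)-\psi(x)}+\ip{b-\psi(y)}{\psi(x)-\psi(y)}\le8\sigma W=R^2/8 .
\]
So no edge of length in $(R/2,R]$ survives. Do this independently for all such $j$ and intersect the resulting sets. The values of $\kappa$ sum to $O((A/R_0)^2)\sum_j4^{-j}\log^2(2+2^jR_0\sqrt M/A)$, which gives the stated bound.
\end{proof}

\section{Euclidean Subsets of {\boldmath$\ell_1$}}

We first construct the map for one band, and then deduce Theorem \ref{thm:main} in Sections \ref{sec:bounded} and \ref{sec:general}. Let $w=2\log_2L$. For an integer $a$, put
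\[
I=\{a,\ldots,a+L-1\},\qquad\rho=2^a,\qquad s=\rho/L^2=2^{a-w},\qquad\Delta=2^{a+L}.
\]
The functions $\gamma_i$ always refer to the whole set $X$.

\begin{theorem}\label{thm:band}
Let $B\ge L$ and $g\ge B/L$. Let $X_0\subset X$ be a nonempty set whose points satisfy
\[
\sum_{i=a-w}^{a+L+2}\gamma_i(x)\le B,\qquad\sum_{i=a-w}^a\gamma_i(x)\le g .
\]
Then there is a random set $X'\subset X_0$, containing each point of $X_0$ with probability at least $\exp(-\tO(1+g/L^2+B/L^3))$, and a map $\varphi:X'\to\ell_2$, such that for all $x,y\in X'$:
\begin{enumerate}
\item[(a)] Local constancy: $\varphi(x)=\varphi(y)$ if $d(x,y)\le s$.
\item[(b)] Boundedness: $\|\varphi(x)\|\le\tO(\Delta)$.
\item[(c)] Lipschitz condition: $\|\varphi(x)-\varphi(y)\|\le\tO(L^{5/2})\,d(x,y)$.
\item[(d)] Separation: $\|\varphi(x)-\varphi(y)\|\ge2^i/3$ if $i\in I$ and $d(x,y)\ge C_*2^i$, where $C_*$ is an absolute constant.
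\end{enumerate}
\end{theorem}

\subsection{Embedding for a single band}

The construction has seven steps. The absolute constants $C_1,C_2$ are fixed in Lemma \ref{lem:typical}.

\begin{description}
\item[Step 1 (Discretization):]
Let $Y$ be an $s$-net of $X_0$, and let $\pi:X_0\to Y$ be a nearest-point map.

\item[Step 2 (Projections for Each Scale):]
For $\alpha=(i,j)$ with $i\in I$ and $0\le j\le\log_2L$, let $X_\alpha$ consist of those $x\in X_0$ for which $j$ is the least nonnegative integer with $\gamma_i(x)\le2^jB/L$. Discard the indices with $X_\alpha=\emptyset$. Put $r_\alpha=2^i$ and $\beta_\alpha=32\cdot2^jB/L$. Let $u_\alpha$ be the entropic projection, with parameters $(r_\alpha,\beta_\alpha)$, onto an $r_\alpha$-net $N_\alpha$ of $X_\alpha$. This net is sparse by Lemma \ref{lem:growth}(iv). Define
\[
\chi_\alpha(x)=\max\{0,\,1-4d(x,X_\alpha)/r_\alpha\},\qquad S(x)=\{\alpha:\chi_\alpha(x)>0\},
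\]
and $f_x(\xi)=\bigoplus_{\alpha\in S(x)}\sqrt{r_\alpha}\,u_\alpha(\xi)$.

\item[Step 3 (Noise and Thresholding):]
Let $h$ be the entropic projection, with parameters $(\rho,32g)$, onto a $\rho$-net of $X_0$. Put $\sigma=\frac18\sqrt{\rho/(32g)}$. Let $\tau:\mathbb R\to[0,1]$ equal $0$ below $\frac13$, equal $1$ above $\frac23$, and be linear in between. For $b\in H$ let $\xi(b)=\tau(h(b))$, applying $\tau$ coordinatewise. Draw one Gaussian vector $G_0\in H$, and for $x\in Y$ set
\[
b_x=h(x)+\sigma G_0,\qquad\xi_x=\xi(b_x).
\]
Call a pair $(b,b')$ \emph{faithful to $x$} if
\[
\|h(b)-x\|^2\le C_1\rho,\qquad\|h(b')-x\|^2\le C_1\rho,\qquad\|f_x(\xi(b))-f_x(\xi(b'))\|^2\le C_2L\rho^2 .
\]
Let $A_x=\{b:(b_x,b)\text{ is faithful to }x\}$ and $Y_1=\{x\in Y:\Pr_G[h(x)+\sigma G\in A_x]\ge\frac34\}$.

\item[Step 4 (Gluing Scales):]
For $x\in Y_1$ let $z(x)=\bigoplus_\alpha z_\alpha(x)$, where
\[
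z_\alpha(x)=\chi_\alpha(x)\,T_{r_\alpha}\big(\sqrt{r_\alpha}\,u_\alpha(\xi_x)\big).
\]

\item[Step 5 (Clustering):]
Join points of $Y_1$ at distance at most $3s$. Apply Lemma \ref{lem:hub} with the map $h$, the parameter $\sigma$ and the sets $A_x$. The value of $\kappa$ is given in Lemma \ref{lem:cluster}.

\item[Step 6 (Removing Stretched Pairs):]
For each power of two $t\in[s,4\Delta]$, join points of $Y_1$ at distance at most $t$. Apply Lemma \ref{lem:section} with the map $z$ and $R_0=L^{5/2}t$.

\item[Step 7 (Rounding):]
Given $G_0$, perform the restrictions of Steps 5 and 6 independently, and let $Y'$ be their intersection. Group the points of $Y'$ into clusters according to their hubs from Step 5, and choose a representative in each cluster. Let $X'=\pi^{-1}(Y')$. For $x\in X'$, let $x^*$ be the representative of the cluster of $\pi(x)$, and set $\varphi(x)=z(x^*)$.
\end{description}

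\subsection{Proof of Theorem \ref{thm:band}}

We start with four observations. First, there are $\tO(L)$ indices $\alpha$, with at most $K=1+\log_2L$ per scale. If $(i,j)\in S(x)$ and $j\ge1$, then Lemma \ref{lem:growth}(ii) gives $2^{j-1}B/L\le4\gamma_{i-1}(x)$. Summing a geometric series in $j$,
\begin{equation}\label{eq:mass}
\sum_{\alpha\in S(x)}\beta_\alpha\le O(1)\sum_{i\in I}\big(B/L+\gamma_{i-1}(x)\big)=O(B),\qquad\forall x\in X_0 .
\end{equation}
Second, $T_{r_\alpha}$ is $1$-Lipschitz with values of norm $r_\alpha$, and $\chi_\alpha$ is $(4/r_\alpha)$-Lipschitz. Therefore
\begin{equation}\label{eq:product}
\|z_\alpha(x)-z_\alpha(y)\|\le\min\{\chi_\alpha(x),\chi_\alpha(y)\}\sqrt{r_\alpha}\,\|u_\alpha(\xi_x)-u_\alpha(\xi_y)\|+4d(x,y).
\end{equation}
Third, $\tau(v)$ agrees with $x$ wherever $|v-x|\le\frac13$. So for $v\in H$ and $x\in X$,
\begin{equation}\label{eq:support}
\nu\{\tau(v)\ne x\}\le9\|v-x\|^2 .
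\end{equation}
Fourth, if $x\in Y_1$ then $A_x\neq\emptyset$. Hence $\|h(b_x)-x\|^2\le C_1\rho$, and $\|\xi_x-x\|^2=O(\rho)$ by \eqref{eq:support}.

\paragraph{Analysis of the survival probability.}
We treat Steps 3, 5 and 6 in turn.

\begin{lemma}\label{lem:typical}
For suitable $C_1,C_2$, every $x\in Y$ lies in $Y_1$ with probability at least $\frac12$.
\end{lemma}

\begin{proof}
Let $c_0$ be a point of the $\rho$-net with $d(x,c_0)\le\rho$. Lemma \ref{lem:proj}(ii), without noise, gives $\|h(x)-c_0\|^2\le16\rho$. A second application, now with noise, shows that $v(G)=h(h(x)+\sigma G)$ satisfies $\E\|v(G)-x\|^2=O(\rho)$. Choose $C_1$ so that $\Pr[\|v(G)-x\|^2>C_1\rho]\le\frac1{24}$.

Let $P$ be the nearest-point projection onto the ball in $H$ of radius $\sqrt{C_1\rho}$ about $x$, and let $\bar\xi(G)=\tau(Pv(G))$. As a map into $H$, $\bar\xi$ is $6\sigma$-Lipschitz. By \eqref{eq:support}, any two of its values differ on a set of measure at most $18C_1\rho$. By Cauchy--Schwarz, $\bar\xi$ is therefore $\eta$-Lipschitz into $L_1(\nu)$, where $\eta=O(\sigma\sqrt\rho)=O(\rho/\sqrt g)$. Lemma \ref{lem:proj}(iii) and \eqref{eq:mass} now give
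\[
\E\|f_x(\bar\xi(G_0))-f_x(\bar\xi(G))\|^2\le8\eta^2\sum_{\alpha\in S(x)}\beta_\alpha=O(\rho^2B/g)=O(L\rho^2).
\]
Choose $C_2$ so that this squared norm exceeds $C_2L\rho^2$ with probability at most $\frac1{24}$. We have $\bar\xi(G)=\xi(h(x)+\sigma G)$ whenever $v(G)$ lies in the ball. Hence $(b_x,h(x)+\sigma G)$ fails to be faithful to $x$ with probability at most $\frac18$. Markov's inequality over $G_0$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:cluster}
In Step 5, Lemma \ref{lem:hub} applies with $\kappa=\tO(1+g/L^2)$.
\end{lemma}

\begin{proof}
Neighbors $x,y$ satisfy $\|h(x)-h(y)\|^2\le4d(x,y)\le12s=O(g/L^2)\,\sigma^2$, which is the first hypothesis.

By Lemma \ref{lem:growth}(iii), a neighborhood has at most $e^{4g}$ points. Apply Lemma \ref{lem:complexity} on it to the single projection $h$, with the points themselves as inputs, $U=\emptyset$ and $\delta=6s$. The variances are at most $16\rho$ by Lemma \ref{lem:proj}(ii), so $\ell=O(\log L)$. Thus $h$ has complexity at most some $A$ with $s\sqrt{g/\rho}\le A\le\tO(s\sqrt{g/\rho})$. In \eqref{eq:dudley} take $R=\sqrt{12s}$ and $M=4g$, so that the logarithm is $O(\log L)$. We obtain
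\[
\E\max_{y\sim x}\ip G{h(y)-h(x)}=\tO(s\sqrt{g/\rho})=\tO(g/L^2)\,\sigma .
\]
The hypothesis on $A_x$ holds by the definition of $Y_1$.
\end{proof}

\begin{lemma}\label{lem:stretch}
For $x\in Y_1$ and $s\le t\le4\Delta$, the set $Y_1\cap B(x,t)$ has at most $e^B$ points, and on it $z$ has complexity $\tO(\sqrt{B(\rho t+Lt^2)})$.
\end{lemma}

\begin{proof}
The cardinality bound is Lemma \ref{lem:growth}(iii). Let $y,y'\in Y_1\cap B(x,t)$, and write $v_y=h(b_y)$. Since $h$ is $2$-Lipschitz, $\|v_y-v_x\|\le4\sqrt t$. Hence $\|\xi_y-\xi_{y'}\|^2=O(t)$.

Let $U=\{|v_x-x|>\frac16\}$, so that $\nu(U)\le36C_1\rho$. Outside $U$, the function $\xi_y$ can differ from $x$ only where $|v_y-v_x|>\frac16$, which is a set of measure $O(t)$. Thus $\int_{\Omega\setminus U}|\xi_y-\xi_{y'}|\,d\nu=O(t)$.

For $\alpha\in S(x)$ there is $c_0\in N_\alpha$ with $d(x,c_0)\le2r_\alpha$. Then $\|\xi_y-c_0\|^2=O(\rho+t+r_\alpha)=O(\Delta)$, and Lemma \ref{lem:proj}(ii) bounds the variances by $O(\Delta)$. So Lemma \ref{lem:complexity} applies with $\delta=\Theta(t)$ and $\ell=O(L)$. By \eqref{eq:mass}, the map $y\mapsto f_x(\xi_y)$ has the asserted complexity.

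It remains to pass to $z$. For $\alpha\notin S(x)$ we have $\|z_\alpha(y)\|\le4t$. Together with \eqref{eq:product}, this gives
\[
\|z(y)-z(y')\|\le\|f_x(\xi_y)-f_x(\xi_{y'})\|+E,\qquad E=\tO(\sqrt L\,t).
\]
For $R\ge2E$, use the partition for $y\mapsto f_x(\xi_y)$ at diameter $R/2$. For $R<2E$, use singletons, of which there are at most $e^B\le e^{4BE^2/R^2}$.
\end{proof}

In Step 6 we may thus take $M=B$ and a complexity bound $A$ with $BLt^2\le A^2\le\tO(B(\rho t+Lt^2))$. The logarithm in Lemma \ref{lem:section} is then $O(\log L)$. There are $O(L)$ values of $t$, and $\rho/t\le L^2$, so the exponents of these restrictions sum to
\[
\sum_t\tO\Big(\frac{B(\rho/t+L)}{L^5}\Big)=\tO(B/L^3).
\]
With Lemmas \ref{lem:typical} and \ref{lem:cluster}, this gives the survival probability stated in Theorem \ref{thm:band}.

\paragraph{Analysis of the distances.}
Suppose $x,y\in Y'$ have the same hub $b$. Then $b\in A_x\cap A_y$, so both points lie within $\sqrt{C_1\rho}$ of $h(b)$ in $H$, and $d(x,y)\le4C_1\rho$. The first term of \eqref{eq:product} vanishes unless $\alpha\in S(x)\cap S(y)$. For those $\alpha$, compare both $u_\alpha(\xi_x)$ and $u_\alpha(\xi_y)$ with $u_\alpha(\xi(b))$. By faithfulness,
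\begin{equation}\label{eq:cell}
\|z(x)-z(y)\|\le2\sqrt{C_2L}\,\rho+\tO(\sqrt L)\,d(x,y)=\tO(\sqrt L\,\rho)=\tO(L^{5/2}s).
\end{equation}
Now let $x,y\in X'$ be arbitrary.

\begin{enumerate}
\item[(a)] If $d(x,y)\le s$ then $d(\pi(x),\pi(y))\le3s$. These two points have the same hub, so $x^*=y^*$.

\item[(b)] We have $\|\varphi(x)\|^2\le\sum_\alpha r_\alpha^2\le K\Delta^2$.

\item[(c)] By (a) and (b), we may assume $s<d(x,y)\le\Delta$. Let $t$ be the least power of two with $t\ge3d(x,y)$. Then $d(\pi(x),\pi(y))\le t\le4\Delta$, and Step 6 ensures that $\|z(\pi(x))-z(\pi(y))\|\le L^{5/2}t$. By \eqref{eq:cell}, passing to $x^*$ and $y^*$ adds only $\tO(L^{5/2}s)$.

\item[(d)] Put $r=2^i\ge\rho$, and take $\alpha=(i,j)$ with $x^*\in X_\alpha$. Then $\|z_\alpha(x^*)\|=r$, so we are done if $\chi_\alpha(y^*)=0$. Otherwise, both $x^*$ and $y^*$ are within distance $2r$ of $N_\alpha$. Lemma \ref{lem:proj}(ii), together with $d(x,x^*)=O(\rho)$, gives $\|u_\alpha(\xi_{x^*})-x\|=O(\sqrt r)$, and likewise for $y$. For a large constant $C_*$ it follows that
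\[
\|u_\alpha(\xi_{x^*})-u_\alpha(\xi_{y^*})\|\ge\sqrt{d(x,y)}-O(\sqrt r)\ge\sqrt r .
\]
Hence $\ip{z_\alpha(x^*)}{z_\alpha(y^*)}\le r^2e^{-1/2}$, and $\|z_\alpha(x^*)-z_\alpha(y^*)\|\ge(1-e^{-1/2})r\ge r/3$.
\end{enumerate}
Theorem \ref{thm:band} is proved. \qed

\subsection{Bounded aspect ratio}\label{sec:bounded}

The aspect ratio of a finite metric space is its diameter divided by its least nonzero distance.

\begin{lemma}\label{lem:bounded}
Every finite $X\subset\ell_1$ of aspect ratio at most $2^{L^3}$ has a subset of size at least $|X|^{1-\tO(L^{-3})}$ and Euclidean distortion $\tO(L^{5/2})$.
\end{lemma}

\begin{proof}
Let $m=\log|X|$. If $m\le L^5$, then $X$ itself will do, by \cite{CNR24}. Assume $m>L^5$.

The integers $\lfloor\log_2(d(x,y)/C_*)\rfloor$, for $x\ne y$, lie in an interval of length $O(L^3)$. For each residue modulo $L$, this interval is covered by $O(L^2)$ disjoint bands $\{a,\ldots,a+L-1\}$ whose first elements $a$ have that residue. By Lemma \ref{lem:growth}(i) and averaging, each $x$ has a residue for which $\sum_a\sum_{i=a-w}^a\gamma_i(x)\le8m(w+1)/L$. For the bands of this residue, put
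\[
B_a(x)=L+\Big\lceil\sum_{i=a-w}^{a+L+2}\gamma_i(x)\Big\rceil,\qquad
g_a(x)=\Big\lceil B_a(x)/L+\sum_{i=a-w}^a\gamma_i(x)\Big\rceil .
\]
Then $\sum_aB_a(x)=O(m)$ and $\sum_ag_a(x)=\tO(m/L)$.

The residue and these $O(L^2)$ integers take at most $\exp(O(L^2\log m))$ joint values. Since $m>L^5$, this is $\exp(\tO(m/L^3))$. Let $X_0$ be a largest set of points on which they all agree. Apply Theorem \ref{thm:band} to $X_0$, independently for each band, and intersect the resulting sets. Each point of $X_0$ survives with probability at least
\[
\exp\Big(-\sum_a\tO\big(1+g_a/L^2+B_a/L^3\big)\Big)=\exp(-\tO(m/L^3)).
\]
So some outcome $X'$ has the required size.

Embed $X'$ by the direct sum of the maps $\varphi_a$, and consider a pair at distance $t$. By (d), one of the bands separates it by $\Omega(t)$. By (a), the bands with $2^{a-w}\ge t$ contribute nothing. By (b), the bands with $2^{a+L}\le t$ contribute a geometric series with sum $\tO(t)$. At most two bands remain, and by (c) they contribute $\tO(L^{5/2})t$.
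\end{proof}

\subsection{Arbitrary aspect ratio}\label{sec:general}

We now prove Theorem \ref{thm:main}. Fix $\eta=\tO(L^{-3})$, with $\eta\ge L^{-3}$, such that Lemma \ref{lem:bounded} provides subsets of size $|X|^{1-\eta/2}$. Choose $L=O(\eps^{-1/3}\log^{O(1)}(2/\eps))$ so that $5\eta\le\eps$. We need a weighted form of Lemma \ref{lem:bounded}, which is derived from it in Appendix \ref{app}.

\begin{lemma}\label{lem:weighted}
Let $V\subset\ell_1$ be a finite set of aspect ratio at most $2^{L^3}$, with positive weights $\mu_v$. Then some $V'\subset V$ satisfies $c_2(V')=\tO(L^{5/2})$ and $\sum_{v\in V'}\mu_v^{1-\eta}\ge(\sum_{v\in V}\mu_v)^{1-\eta}$.
\end{lemma}

\paragraph{Creating gaps.}
Let $|X|=n$. Choose $o$ uniformly from $\{1,\ldots,L^3\}$, and put $t_k=2^{kL^3+o}$ for $k\in\mathbb Z$. For each $k$, independently order $X$ at random. Keep $x$ if, for every $k$, the first point of $B(x,5t_k)$ in the $k$th order lies in $B(x,t_k/2)$. Given $o$, this has probability $\prod_k|B(x,t_k/2)|/|B(x,5t_k)|$. Averaged over $o$, the logarithm of this product is at least $-4L^{-3}\log n$, by telescoping. By Jensen's inequality, some outcome $X_1$ has at least $n^{1-4/L^3}$ points.

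If $x,y\in X_1$ and $d(x,y)\le4t_k$, then the first point for each of them lies in the larger ball of the other. The two first points thus coincide, and $d(x,y)\le t_k$. Consequently, $X_1$ splits into \emph{level-$k$ classes} of diameter at most $t_k$, whose mutual distances exceed $4t_k$. As $k$ varies, the classes form a rooted tree whose leaves are the points of $X_1$.

\paragraph{Selecting children.}
Choose a representative in each class. The representatives of the children of a class $P$ have aspect ratio at most $2^{L^3}$. Weight each by the size of its class, and retain the children that Lemma \ref{lem:weighted} selects. Let $X'$ be the set of leaves reachable from the root through retained children. By induction from the leaves, at least $|P|^{1-\eta}$ leaves are reachable from $P$. So
\[
|X'|\ge n^{(1-4/L^3)(1-\eta)}\ge n^{1-\eps}.
\]

\paragraph{The embedding.}
For each class $P$, let $\psi_P$ be a $1$-Lipschitz Euclidean embedding of the representatives of its retained children, with contraction $\tO(L^{5/2})$ and with $0$ in its image. For $x\in X'\cap P$, let $\Phi_P(x)$ be the value of $\psi_P$ at the representative of the child containing $x$. For $x\notin P$, let $\Phi_P(x)=0$. Put $\Phi=\bigoplus_P\Phi_P$.

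Suppose $x,y\in X'$ lie in distinct level-$k$ children of $P$. The distance between the two representatives differs from $d(x,y)$ by at most $2t_k\le d(x,y)/2$. Hence
\[
d(x,y)/\tO(L^{5/2})\le\|\Phi_P(x)-\Phi_P(y)\|\le\tfrac32d(x,y).
\]
Proper ancestors of $P$ contribute nothing. At each level $k'\le k$, two classes contribute, each at most $t_{k'}$, for a total of $O(t_k)=O(d(x,y))$. Thus $\Phi$ has distortion $\tO(L^{5/2})$, which proves Theorem \ref{thm:main}. \qed

{\small
\begin{thebibliography}{KLMN05}
\bibitem[BFM86]{BFM86} J.~Bourgain, T.~Figiel and V.~Milman. On Hilbertian subsets of finite metric spaces. \emph{Israel J. Math.} 55, 1986.
\bibitem[BLMN05]{BLMN05} Y.~Bartal, N.~Linial, M.~Mendel and A.~Naor. On metric Ramsey-type phenomena. \emph{Ann. of Math.} 162, 2005.
\bibitem[BRS11]{BRS11} Y.~Bartal, B.~Recht and L.~Schulman. Dimensionality reduction: beyond the Johnson--Lindenstrauss bound. \emph{SODA}, 2011.
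\bibitem[CKR05]{CKR05} G.~Calinescu, H.~Karloff and Y.~Rabani. Approximation algorithms for the $0$-extension problem. \emph{SIAM J. Comput.} 34, 2005.
\bibitem[CNR24]{CNR24} A.~Chang, A.~Naor and K.~Ren. Random zero sets with local growth guarantees. arXiv:2410.21931. Extended abstract in \emph{STOC}, 2025.
\bibitem[GK15]{GK15} L.-A.~Gottlieb and R.~Krauthgamer. A nonlinear approach to dimension reduction. \emph{Discrete Comput. Geom.} 54, 2015.
\bibitem[KLMN05]{KLMN05} R.~Krauthgamer, J.~R.~Lee, M.~Mendel and A.~Naor. Measured descent: a new embedding method for finite metrics. \emph{Geom. Funct. Anal.} 15, 2005.
\bibitem[KT02]{KT02} J.~Kleinberg and \'E.~Tardos. Approximation algorithms for classification problems with pairwise relationships. \emph{J. ACM} 49, 2002.
\bibitem[MN07]{MN07} M.~Mendel and A.~Naor. Ramsey partitions and proximity data structures. \emph{J. Eur. Math. Soc.} 9, 2007.
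\bibitem[PT86]{PT86} A.~Pajor and N.~Tomczak-Jaegermann. Subspaces of small codimension of finite-dimensional Banach spaces. \emph{Proc. Amer. Math. Soc.} 97, 1986.
\bibitem[Sch38]{Sch38} I.~J.~Schoenberg. Metric spaces and positive definite functions. \emph{Trans. Amer. Math. Soc.} 44, 1938.
\end{thebibliography}
}

\appendix
\section{Omitted proofs}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:growth}]
For fixed $j$, the logarithms in the definition of $\gamma_l(x)$ telescope over $l$ to $(j+3)\log|X|$. Since $\sum_j2^{-j}(j+3)=8$, we get (i).

For (ii), note that $B(x',2^{i-1})\supset B(x,2^{i-2})$ and $B(x',2^{i+j+2})\subset B(x,2^{i+j+3})$. So the $j$th term of $\gamma_i(x')$ is at most four times the $(j+2)$nd term of $\gamma_{i-1}(x)$.

For (iii), the balls $B(c,2^{i-1})$ with $c\in N\cap B(x,2^k)$ are disjoint. If $c$ is the center of the smallest one, then all of them lie in $B(c,2^{k+2})$. Their number is thus at most $|B(c,2^{k+2})|/|B(c,2^{i-1})|$. The logarithm of this ratio is at most $2^{k-i}\gamma_i(c)$, by the term $j=k-i$. It is also at most $\sum_{l=i}^k\gamma_l(c)$, by the terms $j=0$.

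For (iv), group the points $c\ne c_0$ by the integer $j\ge1$ with $2^{i+j-1}<d(c_0,c)\le2^{i+j}$. By (iii), the sum in the definition of sparsity is at most $1+\sum_{j\ge1}e^{2^j\gamma-2^{j+1}\gamma}<2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tail}]
Let $a=\theta/\zeta$ and $Z^{(k)}=Z-Z_k$. Use independence, the mean value theorem and $|Z_k|\le\zeta$, and then Hoeffding's lemma:
\begin{align*}
\E[Z\sinh(aZ)]&=\sum_k\E\big[Z_k\big(\sinh(aZ)-\sinh(aZ^{(k)})\big)\big]\\
&\le ae^{a\zeta}\sum_k\E Z_k^2\cdot\E\cosh(aZ^{(k)})\le\frac\theta\zeta\,e^{\theta+\theta^2/8}\,\E Z^2 .
\end{align*}
Finally, $|Z|1_{\{|Z|>\theta\zeta\}}\le Z\sinh(aZ)/\sinh(\theta^2)$, and $\theta e^{\theta+\theta^2/8}/\sinh(\theta^2)=O(e^{-\theta^2/2})$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:weighted}]
Normalize the weights to sum to $1$, and order them as $\mu_1\ge\mu_2\ge\cdots$. Choose an integer $q\ge3$ with $\log q=O(\eta^{-1}\log(2/\eta))$ such that $j^{\eta/2}\ge8\eta^{-1}\log^2j$ for all $j\ge q$. Let $p=1-\mu_1$ and $T=\sum_{j>q}\mu_j$.

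Suppose first that $T\le\eta p/4$, and keep the $q$ heaviest points. By \cite{CNR24}, their distortion is $O(\sqrt{\log q})=\tO(L^{3/2})$. For $j\ge2$ we have $\mu_j\le\frac12$, so $\mu_j^{1-\eta}\ge(1+\eta/2)\mu_j$. Therefore
\[
\sum_{j\le q}\mu_j^{1-\eta}\ge\mu_1+(1+\eta/2)(1-\eta/4)p\ge1 .
\]

Suppose now that $T>\eta p/4$. Since $\sum_{j>q}1/(j\log^2j)\le1$, some $j>q$ has $\mu_j\ge T/(j\log^2j)$. Apply Lemma \ref{lem:bounded} to the points $2,\ldots,j$. It gives a set $V''$ of at least $\frac12j^{1-\eta/2}$ points, and
\[
\sum_{v\in V''}\mu_v^{1-\eta}\ge\frac{j^{\eta/2}\,T}{2\log^2j}\ge p .
\]
Adding the heaviest point $v_1$ raises this sum to at least $1$. It increases the distortion by only a constant factor: take a $1$-Lipschitz embedding of $V''$, and map $v_1$ to the image of its nearest point in $V''$, displaced by $d(v_1,V'')$ in a new orthogonal direction.
\end{proof}

\end{document}
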